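\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb C}
\def\CP{\mathbb{CP}}
\def\A{\mathcal A}
\def\O{\mathcal O}
\def\e{\epsilon}
\def\p{\partial}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title[Pseudoholomorphic branched covers]{Symplectic 4-manifolds are pseudoholomorphic branched covers of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Auroux and Katzarkov~\cite{Aur,AK} strengthened Donaldson's theorem on Lefschetz pencils~\cite{Don} by presenting every closed symplectic $4$--manifold as a branched cover of $\CP^2$. Lambert-Cole, Meier and Starkston~\cite{LMS} used these covers to construct symplectic trisections, a goal set by Gay~\cite{Gay}. The branch curves may have negative nodes, which a holomorphic curve cannot have, and to our knowledge it has remained open whether these can be avoided. We show that they can. Every closed symplectic $4$--manifold with rational symplectic class covers $\CP^2$ by a map which is holomorphic for tame almost complex structures, and whose branch curve has only cusps and positive nodes. After a stabilization, negative nodes can also be removed from the uniqueness theorem of Auroux and Katzarkov. This is the symplectic counterpart of the generic projection of an algebraic surface to the plane.
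\end{abstract}

\maketitle

\section{Introduction}

We start with two definitions. Closed $4$--manifolds are smooth, oriented and connected. We write $[t:x:y]$ for points of $\CP^2$, use $(x,y)$ as coordinates where $t=1$, and let $\omega_0$ be the Fubini--Study form with lines of area one. The \emph{pole} is $[0:0:1]$, lines through it are \emph{vertical}, and $\pi[t:x:y]=[t:x]$. A \emph{graph} is a smooth local section $y=u(x)$ of $\pi$, not necessarily holomorphic.

\begin{definition}\label{D:curve}
A \emph{braided curve} is a compact set $D\subset\CP^2$, missing the pole, which is locally a graph except at finitely many \emph{special points}. These lie on distinct vertical lines, and each is of one of the following kinds.
\begin{itemize}
\item A \emph{tangency}: locally $D$ is a smooth complex curve, simply tangent to the vertical line.
\item A \emph{cusp}: locally $D$ is a complex curve with an ordinary cusp whose tangent line is not vertical.
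\item A \emph{node}: locally $D$ is the union of two graphs whose difference has a nondegenerate zero. The node is \emph{positive} or \emph{negative} according to the index of this zero.
\end{itemize}
A vertical line containing no special point is \emph{regular}.
\end{definition}

\begin{definition}\label{D:cover}
A \emph{braided covering} is a connected branched covering $f\colon X\to\CP^2$, branched along a braided curve $D$, in which the monodromy of each meridian of $D$ is a transposition. The two transpositions at a node must be disjoint, and those at a cusp must generate a copy of $S_3$. The covering is \emph{positive} if $D$ has no negative nodes. It is \emph{ample} if its degree $n$ exceeds the genus $g$ of the preimage of a regular vertical line. An \emph{isotopy} is a smooth family of braided coverings.

Suppose that an arc in a regular vertical line joins two points of $D$, otherwise misses $D$, and has disjoint transpositions at its ends. Over a small disk of vertical lines we may push one branch along the arc and across the other, creating a positive and a negative node. This operation and its inverse are \emph{node moves}. Coverings related by isotopies and node moves are \emph{node equivalent}.
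\end{definition}

The total space of a braided covering is a closed $4$--manifold. It carries a natural isotopy class $\Omega(f)$ of symplectic forms in the class $f^*[\omega_0]$, whose construction is recalled below. We will use the following result. Its authors encode braided coverings by braid monodromy factorizations; for the translation see also~\cite{KK}.

\begin{theorem}[Auroux~\cite{Aur}, Auroux--Katzarkov~\cite{AK}]\label{T:AK}
Let $(X,\omega)$ be a closed symplectic $4$--manifold, and fix an integral lift of $[\omega]$. For every large $k$, approximately holomorphic sections give a braided covering $f_k\colon X\to\CP^2$ with $k\omega\in\Omega(f_k)$. The covering so obtained is well defined up to node equivalence.
\end{theorem}

For $f_k$ we have $n=k^2[\omega]^2$ and $2g-2=n+kK_X\cdot[\omega]$, so $f_k$ is ample for large $k$. If its branch curve has a negative node then, by positivity of intersections, $f_k$ is not holomorphic for any almost complex structures. Our two theorems remove negative nodes from the existence and the uniqueness statements.

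\begin{theorem}\label{T:exist}
Let $(X,\omega)$ be a closed symplectic $4$--manifold with $[\omega]$ rational. There is a positive braided covering $f\colon X\to\CP^2$ such that $\Omega(f)$ contains a positive multiple of $\omega$. Moreover there are smooth almost complex structures $J$ on $X$ and $J'$ on $\CP^2$, tamed by $\omega$ and $\omega_0$, for which $f$ is holomorphic. The branch curve is $J'$--holomorphic, $J'$ is integrable near it, and its only singularities are ordinary cusps and positive nodes.
\end{theorem}

\begin{theorem}\label{T:unique}
Fix an integer $N\geq100$. There is an operation $S$ on isotopy classes of ample braided coverings which preserves the total space, positivity and node equivalence, and which multiplies $\Omega$ by $N$. It has the following properties.
\begin{enumerate}
\item If $f$ has $j$ negative nodes, then $S^jf$ is node equivalent to a positive covering.
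\item If $f$ and $f'$ are positive and node equivalent, then $S^mf$ and $S^mf'$ are isotopic for all large $m$.
\end{enumerate}
\end{theorem}

Thus for each large $k$ the manifold $(X,\omega)$ determines a positive covering up to isotopy and the stabilization $S$, with no node moves.

The idea of the proof is to put a negative node on the line at infinity. Seen from inside a large ball, the two branches through it then wind twice around each other, exactly as two tangent complex branches do near their point of tangency. We construct an algebraic branch curve with such a tangency, using the cone over the preimage of the line at infinity, and we graft the affine part of the old curve into its singular point. One more definition will help us keep track of symplectic forms.

\begin{definition}\label{D:adapted}
For $\mu\in\C$, let $J_\mu$ be the complex structure on a tangent space of $\C^2$ whose $(1,0)$--forms are spanned by $dx$ and $dy-\mu\,d\bar x$. Projective transformations fixing the pole preserve this family of structures, so it makes sense everywhere except at the pole. A smooth finite-to-one map $f$ from a closed almost complex $4$--manifold $(X,J)$ to $\CP^2$ is \emph{adapted} if $df$ is everywhere complex linear from $J$ to $J_\mu$, where $\mu$ depends continuously on the point of $X$ and vanishes near the preimage of the pole.
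\end{definition}

\begin{proof}[Proof of Theorems~\ref{T:exist} and~\ref{T:unique}]
Fix $N\geq100$.

\step{Step 1: Symplectic forms.}
We recall an argument of Thurston and Gompf~\cite{Gom04}. Let $(f,J)$ be adapted. The automorphism $(x,y)\mapsto(x,\e y)$ takes $J_\mu$ to $J_{\e\mu}$. So for small $\e>0$ the pullback $\omega_\e$ of $\omega_0$ by this automorphism tames all the structures $J_\mu$ that occur, and $f^*\omega_\e(v,Jv)>0$ unless $df(v)=0$.

Since the fibers of $f$ are finite, $\CP^2$ has a finite open cover by sets $V_i$ such that each $f^{-1}(V_i)$ carries an exact form $d\lambda_i$ taming $J$. Take a subordinate partition of unity $\chi_i$ and put $\eta=d\sum(\chi_i\circ f)\lambda_i$. If $v\ne0$ lies in $\ker df$ then so does $Jv$, and
\[
\eta(v,Jv)=\sum(\chi_i\circ f)\,d\lambda_i(v,Jv)>0.
\]
By compactness of the unit tangent bundle, $f^*\omega_\e+\delta\eta$ tames $J$ for small $\delta>0$. By convexity and Moser's theorem, the closed forms in the class $f^*[\omega_0]$ which tame $J$ are all isotopic. Call their isotopy class $\Omega(f,J)$. Taming is an open condition, so $\Omega$ is constant along any path of adapted pairs in which $J$ varies continuously. We may let the manifold vary in a smooth bundle over the path.

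A braided covering is adapted for a natural $J$. Where $D$ is a complex curve, pull back the complex structure of $\CP^2$. Near a ramification point lying over a graph $y=u(x)$, the covering is $y=u(x)+z^2$, and we declare $(x,z)$ to be holomorphic coordinates. Then $df$ is complex linear from $J$ to $J_\mu$, with $\mu=\p u/\p\bar x$. This defines $J$ and $\mu$ near the ramification curve. Cut $\mu$ off, and define $J$ elsewhere as the pullback of $J_\mu$. The choices of $\mu$ form a convex set, so we get a well defined class $\Omega(f)$. Its representative $f^*\omega_\e+\delta\eta$ is the form used in Theorem~\ref{T:AK}.

At each ramification point this construction uses only the branch of $D$ belonging to that point. It therefore applies equally when graphs with disjoint transpositions are allowed to meet each other in an arbitrary way. We call such coverings \emph{loose}. The class $\Omega$ is constant in smooth families of loose coverings, and in particular under node moves.

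\step{Step 2: The cone.}
Let $f\colon X\to\CP^2$ be an ample braided covering with branch curve $D$. Let $\ell$ be a vertical line which is either regular or passes through a negative node $p$; we refer to these as the \emph{regular case} and the \emph{nodal case}. After a projective transformation fixing the pole, $\ell=\{t=0\}$. Then $F=f^{-1}(\ell)$ is a smooth connected surface of genus $g$, and
\[
h=(y/x)\circ f\colon F\to\CP^1
\]
is a branched covering of degree $n$. It has simple critical points $z_1,\dots,z_d$, with critical values $a_1,\dots,a_d\in\C$. These values are distinct, except that $a_1=a_2$ in the nodal case. Choose open round disks $O_k$ centered at the $a_k$ with disjoint closures, except that $O_1=O_2$ in the nodal case.

Give $F$ the complex structure making $h$ holomorphic. Let $L=h^*\O(1)$, and write $h=s_1/s_0$ with $s_0,s_1\in H^0(L)$. Since $\deg L=n>g$, the bundle $L^m$ is very ample and has $H^1(L^m)=0$ for every $m\ge2$.

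Let $Z$ be the projective cone obtained by adding one point $*$ at infinity to the total space of $L$. It is a normal projective surface, in which the zero section $F$ is an ample Cartier divisor. Let $t$ denote the section of $\O(F)$ cutting out $F$. Each $s\in H^0(L^m)$ pulls back to a section of $\O(mF)$. The point $*$ is resolved by a copy of $F$ whose neighborhood is the total space of $L^{-1}$. There $s/t^m$ is the function defined by $s$, homogeneous of degree $m$ on the fibers. The cone on $h$ is the map $\kappa=[t:s_0:s_1]\colon Z\to\CP^2$, which is branched along the lines $y=a_kx$.

Put $E=\bigoplus_{m=3}^N t^{N-m}H^0(L^m)$, and let $\A$ be the affine space of triples
\[
\varphi=[\,t^N+e_0\;:\;t^{N-1}s_0+e_1\;:\;t^{N-1}s_1+t^{N-2}q+e_2\,],
\qquad q\in H^0(L^2),\ e_i\in E.
\]
The triples without common zeros form a Zariski open set $\A^\circ$. Each of them is a finite map $Z\to\CP^2$ of degree $N^2n$, taking $*$ to the origin.

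Near the exceptional curve, $\varphi$ is $(s_0,s_1+q)$ plus terms of order at least three along the fibers of $L^{-1}$. It therefore lifts to a map into the blow-up of $\C^2$ at the origin, which restricts to $h$ on the exceptional curves. Along the exceptional curve, this lift is a local biholomorphism except at the $z_k$. Near $z_k$, use as coordinates $x\circ\varphi$ and a coordinate $z$ on $F$. Then
\[
y/x=h(z)+x\,(q/s_0^2)(z)+O(x^2).
\]
By the Morse lemma with parameters, the lift has a fold near $z_k$. Its branch curve is a holomorphic graph
\begin{equation}\label{E:germ}
y=v_k(x)=a_kx+c_kx^2+O(x^3),\qquad c_k=(q/s_0^2)(z_k).
\end{equation}

Fix $M$ such that every $O_k$ lies in the disk of radius $M/2$, and let
\[
B=\{|x|\le\rho,\ |y|\le M\rho\}.
\]
For small $\rho$, the component $U$ of $\varphi^{-1}(B)$ containing $*$ is an $n$--fold covering of $B$ branched along the graphs $v_k$, and $v_k/x\in O_k$. A single $\rho$ works for any compact family in $\A^\circ$. All of this also applies to $\kappa$, with $v_k=a_kx$.

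\step{Step 3: Generic maps.}
Call $\varphi\in\A^\circ$ \emph{generic} if the following conditions hold.
\begin{itemize}
\item On $Z\setminus\{*\}$ its only singularities are folds and cusps, and no critical point maps to the origin or the pole.
\item It is injective on this critical set, except for transverse double points of fold curves.
\item Away from the origin its branch curve satisfies Definition~\ref{D:curve}, and has no special point on the line $x=0$.
\item In the nodal case, $c_1\ne c_2$.
\end{itemize}
We claim that the generic maps form a dense, open, connected subset of $\A$.

The linear system $tH^0(L^3)\oplus H^0(L^4)$ embeds $Z\setminus\{*\}$ in projective space. So products of $19$ of its sections span the $4$--jets at any four distinct points. Multiplying by a section of $L^{N-76}$ which vanishes at none of these points, we see that $E$ spans the same jets.

Each way in which one of the first three conditions can fail is an algebraic condition on the jets of $\varphi$ at $j\le4$ distinct points, of codimension greater than $2j$. For $j=1$ these are a common zero, a singularity worse than a cusp, a critical point over the origin or the pole, and a vertical flex or cusp; each has codimension at least $3$. For $j=2$ they are two tangent folds, a cusp meeting a fold, and a node with a vertical branch; each has codimension $5$. Three folds through one point have codimension $7$. Finally, putting a special point on $x=0$, or two special points on one vertical line, is one further condition. Since $Z$ has dimension two and $E$ spans the jets, the maps failing in any of these ways lie in a proper algebraic subset of $\A$. The same is true of the maps with $c_1=c_2$, because $L^2$ separates $z_1$ from $z_2$.

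Genericity is open: near $*$ this follows from~\eqref{E:germ}, and elsewhere from the stability of holomorphic folds, cusps and transverse crossings. An open set containing the complement of a proper algebraic subset is connected, so the claim follows. For the same reasons, along a path of generic maps the branch curve changes by an isotopy.

\step{Step 4: Grafting.}
For large $R$, the part of $D$ over $|x|\ge R$, including $x=\infty$, consists of graphs $y=u_k(x)$ with $u_k/x\in O_k$. A homothety of $\C^2$ changes $f$ by an isotopy and does not change $h$. After applying one, we may assume that $R<\rho/4$ and that the part of $D$ over $|x|\le R$ lies well inside $B$. Call this part the \emph{inner curve}.

A \emph{join} is a collection of graphs $w_k$ over the annulus $R\le|x|\le\rho$ such that $w_k/x\in O_k$, with $w_k=u_k$ near $|x|=R$ and $w_k=v_k$ near $|x|=\rho$. Joins form a convex set. In the nodal case, $w_1$ and $w_2$ are allowed to meet. Let $\Gamma\subset B$ be the union of the inner curve and a join.

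The covering $f$ over the part $|x|\leq R$ of $B$ extends to a loose covering $W\to B$ branched along $\Gamma$. Indeed, use the slope $y/x$ as the coordinate on each vertical line over the annulus. Outside the disks $O_k$, take the covering to be $h$. Over $O_k$, take the component corresponding to $z_k$ to be the double cover branched at $w_k/x$. With $u_k$ or $v_k$ in place of $w_k$, the same recipe describes $f$ near $|x|=R$ and $U\to B$ near $|x|=\rho$. So $W$ and $U$ agree near $\p B$, and we obtain a map
\[
f_{\varphi,\Gamma}\colon (Z\setminus U)\cup W\longrightarrow\CP^2
\]
from a closed manifold. It is adapted: use the complex structure of $Z$ on $Z\setminus U$, and the structure of Step~1 on $W$. Here $\varphi$ may be any member of $\A^\circ$, or $\kappa$.

Now suppose that $\varphi$ is generic. Take $\rho$ so small that only the graphs $v_k$ of its branch curve meet $B$, that they meet each other only at the origin, and that there are no other special points over $|x|\le\rho$. Take $R$ so that $D$ has no special point over $R\le|x|<\infty$. We claim that there is a join whose graphs are pairwise disjoint.

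In the regular case every join has this property. In the nodal case, $(u_2-u_1)/x$ is a function of $1/x$ with a zero of index $-1$ at $1/x=0$. It therefore has winding number $+1$ as $x$ traverses $|x|=R$ counterclockwise, so $u_2-u_1$ has winding number $2$. By~\eqref{E:germ}, the function
\[
v_2-v_1=(c_2-c_1)x^2+O(x^3)
\]
also has winding number $2$ on $|x|=\rho$. The space of ordered pairs of distinct points of $O_1$ is homotopy equivalent to a circle. So the two pairs of boundary values can be joined over the annulus without meeting, which proves the claim.

For such a join, $f_{\varphi,\Gamma}$ is a braided covering. We call it $Sf$ in the regular case and $A(f,p)$ in the nodal case. Its special points are those of the inner curve, together with the tangencies, cusps and positive nodes of an algebraic curve. Hence $Sf$ has the same negative nodes as $f$, while
\begin{equation}\label{E:fewer}
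A(f,p)\text{ has one negative node fewer than }f.
\end{equation}
Both coverings are ample. Their degree is $N^2n$, and by adjunction on $Z$ their genus $g'$ satisfies $2g'-2=N^2n+N(2g-2-n)$. Since $g<n$, this gives $g'<N^2n$.

\step{Step 5: Grafting preserves the symplectic manifold.}
We show that the total space of $f_{\varphi,\Gamma}$ is diffeomorphic to $X$, by a diffeomorphism identifying $\Omega(f_{\varphi,\Gamma})$ with $N\Omega(f)$. Consider the holomorphic map
\[
V=[\,t^N:t^{N-1}x+x^N:t^{N-1}y+y^N\,]\colon\CP^2\to\CP^2 .
\]
Then $V\circ\kappa\in\A^\circ$. Since $\A^\circ$ is connected, it contains a path $\varphi_\tau$ from $V\circ\kappa$ to $\varphi$. Take $\rho$ small enough for $\kappa$ and for this whole path; shrinking $\rho$ and the inner curve changes $f_{\varphi,\Gamma}$ only by a deformation. We make three comparisons.

First, let $\Gamma_0$ come from a join for $\kappa$ which equals the lines $y=a_kx$ for $|x|\ge\rho/2$. Then $f_{\kappa,\Gamma_0}$ is a loose covering with the same inner curve as $f$. Over the disk $|x|\ge R$, the branch curves of both coverings consist of graphs with slopes in the convex sets $O_k$. Linear interpolation of these graphs is a family of loose coverings. So $f_{\kappa,\Gamma_0}$ has the same total space and the same $\Omega$ as $f$.

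Second, for $f_{\kappa,\Gamma_0}$ the function $\mu$ is supported over $B$. There $V$ is the product biholomorphism $(x+x^N,y+y^N)$, which preserves the family $J_\mu$. Thus $V\circ f_{\kappa,\Gamma_0}$ is adapted for the same $J$. It pulls back $[\omega_0]$ to $N$ times the previous class, so its $\Omega$ is $N\Omega(f)$. This map is obtained from $V\circ\kappa$ by replacing the covering near $*$ with one branched along $V(\Gamma_0)$. The maps $(x+sx^N,y+sy^N)$, $0\le s\le1$, give an isotopy between the inner curve and its image under $V$. So $V\circ f_{\kappa,\Gamma_0}$ deforms through adapted maps to $f_{V\circ\kappa,\Gamma_1}$, for some $\Gamma_1$ coming from a join.

Third, joins form a convex set, so we can choose one for each $\varphi_\tau$, smoothly in $\tau$, beginning and ending with the given ones. The resulting manifolds form a smooth bundle over the path, with adapted maps and continuously varying almost complex structures. By Step~1, $\Omega$ is constant along this family. This completes Step~5.

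\step{Step 6: Proof of Theorem~\ref{T:exist}.}
Rescale $\omega$ so that its class is integral, and take an ample covering $f_k$ from Theorem~\ref{T:AK}. Suppose that it has $j$ negative nodes. Apply the operation $A$ to it $j$ times. By~\eqref{E:fewer} and Step~5, the result is a positive braided covering $f\colon X\to\CP^2$ with $kN^j\omega\in\Omega(f)$, after composing with a diffeomorphism of $X$.

A small isotopy makes the two branches at each node into complex lines near that node: replace the graphs by their linear parts, and deform their difference, which is an orientation preserving real linear map, to a complex linear one. Now the branch curve $D$ is complex near all its special points and is an embedded graph elsewhere. So there is a smooth $\mu'$ on $\CP^2$ itself which vanishes near the pole and the special points, and equals $\p u/\p\bar x$ near each graph $y=u(x)$ in $D$.

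Put $J'=J_{\mu'}$. It is integrable near $D$, with local holomorphic coordinates $(x,y-u(x))$, and $D$ is $J'$--holomorphic. Taking $\mu=\mu'\circ f$ in Step~1 gives a smooth $J$ for which $f$ is $(J,J')$--holomorphic. After composing with $(x,y)\mapsto(x,\e y)$, the structure $J'$ is tamed by $\omega_0$. The structure $J$ is tamed by a form in $\Omega(f)$. After composing $f$ with an isotopy of $X$, this form is $kN^j\omega$. This proves Theorem~\ref{T:exist}.

\step{Step 7: Independence of choices.}
We show that the isotopy class of $Sf$ depends only on that of $f$, and that the isotopy class of $A(f,p)$ depends only on that of the pair $(f,p)$.

Along an isotopy of $f$, choose a path of lines $\ell$ which are regular or follow $p$, and a path of coordinates putting $\ell$ at infinity. Any two choices of line and coordinates for a fixed $f$ are also joined by such a path, since the regular lines form a connected set and the projective transformations fixing the pole and $\ell$ form a connected group. We obtain a path of coverings $h$. Because $H^1(L^m)=0$ for $m\ge2$, the spaces $\A$ form an affine bundle over this path. The generic maps are open in the bundle, and dense and connected in each fiber. So given generic maps at the two ends are joined by a path of generic maps.

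By compactness we can use the same $\rho$ and the same homothety throughout, and a join with disjoint graphs can be continued along the path. Shrinking $\rho$ or the inner curve is also an isotopy. It remains to compare two joins with disjoint graphs for the same $f$ and $\varphi$.

In the regular case, interpolate linearly. In the nodal case, such joins are classified up to isotopy by one integer, the relative winding of $w_2-w_1$ along a radius of the annulus. The loop $q\mapsto e^{i\theta}q$ in $\A$ can be perturbed to a loop of generic maps along which $c_2-c_1$ winds once around zero. Continuing a join around this loop changes the integer by one. So all these joins give isotopic coverings.

In all these isotopies the inner curve, with its negative nodes, is simply carried along. Likewise, a node move made away from $\ell$ becomes a node move on the inner curve of the grafted covering. In particular, $S$ preserves node equivalence.

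\step{Step 8: Comparing $A$ and $S$.}
Let $p$ be a negative node of $f$. We prove two statements.
\begin{enumerate}
\item[(a)] $Sf$ is node equivalent to $A(f,p)$.
\item[(b)] If $f$ arises from $f'$ by a node move which creates $p$, then $A(f,p)$ is isotopic to $Sf'$.
\end{enumerate}
Put $p$ on $\ell$ and fix a generic $\varphi$. For (b), first isotope the created pair into a tiny ball. Then choose $R$ so that the region $|x|\geq R$ contains both of its nodes and no other special point.

Move the critical value $a_2$ of $h$ to $a_1+\delta$, for small $\delta\neq0$, to obtain a covering $h_\delta$. Deform $\varphi$ to a nearby map $\varphi_\delta$ in the corresponding space $\A_\delta$. Outside $B$ the branch curve changes only by an isotopy. Inside $B$ it still consists of $d$ graphs, but now
\[
v_2-v_1=x\bigl(\delta+(c_2-c_1)x+O(x^2)\bigr).
\]
This function has a simple zero at the origin and exactly one other zero $x_\delta$ in $|x|\le\rho$, also simple. So $\varphi_\delta$ is generic for $h_\delta$, and its branch curve has a positive node over $x_\delta$.

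Let $f_\delta$ be a braided covering obtained from $f$ by changing only $u_2$, over $|x|>R$ and with slope in $O_1$, so that its restriction to $\ell$ is $h_\delta$. Construct $Sf_\delta$ using $\varphi_\delta$ and a smaller bidisk of radius less than $|x_\delta|$, shrinking the inner curve as necessary. Over $R\le|x|\le\rho$, the grafted branches in $B$ are graphs with slopes in the $O_k$. The first two graphs meet at the nodes of $f_\delta$ lying over $|x|>R$, and at the positive node over $x_\delta$. Now deform $\varphi_\delta$ back to $\varphi$ outside $B$, adjusting these graphs only near $|x|=\rho$. This is an isotopy from $Sf_\delta$ to a covering $f_{\varphi,\Gamma'}$, where $\Gamma'$ comes from a join with the crossings just described.

For (a), choose $f_\delta$ by a small isotopy of $f$ which moves $p$ off $\ell$. Then the first two graphs of the join meet in one negative and one positive node. We can bring these together in the annulus and cancel them by a node move. The result is a join with disjoint graphs, which gives $A(f,p)$.

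For (b), choose $f_\delta$ by cancelling the pair, so that it is isotopic to $f'$. Then the join for $\Gamma'$ has exactly one crossing, a positive node. Over the same annulus, $A(f,p)$ is also given by a join with exactly one positive node, namely the partner of $p$. Any two such joins are isotopic. Indeed, after moving the two nodes to the same point and making the joins agree near it, the only obstruction is the relative winding of $w_2-w_1$ along a radius. Dragging the node once around the annulus changes this winding by one. This proves (b).

\step{Step 9: Proof of Theorem~\ref{T:unique}.}
The operation $S$ is well defined by Step~7, and has the stated general properties by Steps~4, 5 and~7. By (a) and induction, $S^jf$ is node equivalent to the result of applying $A$ at the $j$ negative nodes of $f$ in turn. That covering is positive, which proves (1).

For (2), take a sequence of isotopies and node moves from $f$ to $f'$. A creation of nodes is specified by an arc in a regular vertical line. Such a line and arc can be carried forwards or backwards along the sequence, avoiding the special points and the other moves. So we may make all the creations at the start and all the cancellations at the end. We obtain a covering $f^\sharp$ which arises, up to isotopy, from each of $f$ and $f'$ by creating pairs of nodes over disjoint disks of vertical lines. Since $f$ and $f'$ are positive, the number of pairs is the same in both descriptions: it is the number $m$ of negative nodes of $f^\sharp$.

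Order these nodes and apply $A$ at each in turn. By Step~7, the result is a single isotopy class. Compute it using the first description. By (b), applying $A$ at the first node gives $Sf$ with the other $m-1$ pairs created on its inner curve. Repeating this, the final result is $S^mf$. By the second description it is also $S^mf'$. Applying $S$ again gives the statement for all larger $m$.
\end{proof}

\begin{remark}
Every symplectic form deforms to one with rational class. So Theorem~\ref{T:exist} and Step~1 show that a closed $4$--manifold admits a symplectic structure if and only if it is the total space of a positive braided covering. Moishezon~\cite{Moi} found particular cuspidal curves of this kind which are not isotopic to algebraic curves. We now see that pseudoholomorphic cuspidal plane curves account for all closed symplectic $4$--manifolds. For example, by~\cite{Gom95}, their simple coverings realize all finitely presented fundamental groups.
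\end{remark}

\begin{remark}
For the covering in Theorem~\ref{T:exist}, the map $\pi\circ f$ is a $J$--holomorphic Lefschetz pencil with $n$ base points and one singular fiber for each tangency. If there are $l$ tangencies, Gay's theorem~\cite{Gay} turns it into a $(2g+2n+l-1,\,2g+n-1)$--trisection in the sense of~\cite{GK}. The new feature is that this pencil belongs to a net. By Gromov's theorem~\cite{Gro}, any two points of $\CP^2$ lie on a unique $J'$--holomorphic line, and the preimages of all these lines are $J$--holomorphic curves in $X$.
\end{remark}

\begin{remark}
Positivity also lets us form the Galois closure $\widetilde X\to\CP^2$, as Moishezon and Teicher did for algebraic surfaces~\cite{MT}. The local monodromy groups $S_2$, $S_2\times S_2$ and $S_3$ act as complex reflection groups, so $\widetilde X$ is smooth and $J'$ lifts to it. Step~1 and averaging give an $S_n$--invariant symplectic form. Hence every closed symplectic $4$--manifold is homeomorphic to $\widetilde X/S_{n-1}$ for a symplectic action of some $S_n$ with $\widetilde X/S_n\cong\CP^2$.
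\end{remark}

\begin{remark}
Several ingredients come from earlier work. Shrinking the branch curve towards a union of lines and composing with a self-map of $\CP^2$ is the basis of the degree doubling formula of Auroux and Katzarkov~\cite{AK2}; Smith~\cite{Smi} treated doubling for pencils. Our $S$ is a variant of that operation. Degeneration to the cone over a hyperplane section is classical~\cite{Pin}, and the use of a singular algebraic curve to cap off a link appears in the work of Etnyre and Golla~\cite{EG}. The step that we believe is new is to take the cone over a line through a negative node. The stable equivalence theorems in~\cite{KK,AKS} either enlarge the factorization in a way that changes the covering manifold or allow negative nodes. In~\cite{ADKY}, node moves are dealt with by passing to a quotient of the fundamental group of the curve complement.
\end{remark}

\begin{remark}
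We have not shown that the coverings $f_k$ themselves are positive, nor that positive coverings exist for every large multiple of $[\omega]$. We obtain one multiple $kN^j[\omega]$ and then, by applying $S$ with other values of $N$, all large multiples of that class. Also, Theorem~\ref{T:unique} compares only node equivalent coverings. We do not claim that any two positive coverings which define the same symplectic structure have a common stabilization.
\end{remark}

\end{document}
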